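\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\ida}{\mathfrak{a}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\Fb}{\overline{F}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
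\newtheorem{rem}[equation]{Remark}
\newcommand{\Step}[2]{\par\medskip\noindent\emph{Step #1. #2}}
\newcommand{\Case}[2]{\par\medskip\noindent\emph{Case #1. #2}}

\begin{document}

\title[Horospherical lattices in positive characteristic]{On discrete subgroups that contain a horospherical lattice in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an absolutely almost simple group of rank at least two over a local field $F$ of odd characteristic $p$, not of type $G_2$ if $p=3$. We show that a discrete, Zariski dense subgroup of $G(F)$ is an arithmetic lattice whenever it contains a lattice of some horospherical subgroup. Over the real numbers, this was conjectured by Margulis and proved by Oh and by Benoist and Miquel. It follows that the Raghunathan--Venkataramana theorem on unipotent generators holds for all finite-index subgroups of the two unipotent groups, and not only for congruence subgroups.
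\end{abstract}

\maketitle

\section{Introduction}

Informally, a discrete subgroup of a simple group of higher rank should be arithmetic as soon as it has one cusp of full size. Finite covolume is part of the conclusion here. The following terms make this precise.

\begin{defn}
Let $G$ be a connected semisimple group over a local field $F$.
\begin{itemize}
\item A \emph{horospherical subgroup} of $G$ is the unipotent radical of a proper parabolic $F$-subgroup.
\item Two horospherical subgroups are \emph{opposite} if their normalizers are opposite parabolic subgroups.
\item A \emph{lattice} in an $F$-group $N$ is a discrete subgroup of finite covolume in $N(F)$.
\end{itemize}
\end{defn}

The model is a conjecture of Margulis, which grew out of work of Selberg. Oh \cite{Oh} proved many cases, Benoist and Oh \cite{BO} treated the Borel subgroup of $\SL_3(\mathbb R)$, and Benoist and Miquel proved it in general. We state it for simple groups.

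\begin{thm}[Benoist--Miquel \cite{BM}]\label{real}
Let $G$ be a simple real algebraic group of real rank at least two. If a discrete, Zariski dense subgroup of $G(\mathbb R)$ contains a lattice of a horospherical subgroup, then it is an arithmetic lattice.
\end{thm}

We consider the same problem over nonarchimedean fields. A $p$-adic horospherical group has no lattices, so the question concerns positive characteristic. There, the proof of Theorem~\ref{real} loses its starting point, namely that a lattice in a unipotent group determines a rational structure. A lattice in $\F_q((t))^n$ is only an $\F_p$-subspace. It is not finitely generated, and no global field is attached to it.

\begin{notation}
\begin{itemize}
\item $F$ is a local field of odd characteristic $p$, with normalized absolute value $|\cdot|$, uniformizer $\pi$, and algebraic closure $\Fb$.
\item If $K\subset F$ is a global field, then $\infty$ is the place of $K$ induced by $F$, and $A$ is the ring of elements of $K$ that are integral at every other place.
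\item For a $K$-subgroup $N$ of $\GL_n$ and an ideal $\ida$ of $A$, we let $N(\ida)$ be the principal congruence subgroup of level $\ida$ in $N(A)$.
\end{itemize}
\end{notation}

To our knowledge, the problem has been solved only when the global field is given in advance and the horospherical lattices are congruence subgroups.

\begin{thm}[Raghunathan \cite{Ra}, Venkataramana \cite{V2}]\label{RV}
Let $K$ be a global field of odd characteristic, with a place $\infty$. Let $G$ be a simply connected, absolutely almost simple, isotropic $K$-group whose $K_\infty$-rank is at least two. If $U$ and $U^-$ are the unipotent radicals of opposite minimal parabolic $K$-subgroups, and $\ida\neq0$, then $U(\ida)$ and $U^-(\ida)$ generate a finite-index subgroup of $G(A)$.
\end{thm}

Our main result has neither restriction.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $G$ be a connected, absolutely almost simple $F$-group of $F$-rank at least two, not of type $G_2$ if $p=3$; and
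\item $\Gamma$ be a discrete, Zariski dense subgroup of $G(F)$.
\end{itemize}
If $\Gamma$ contains a lattice of a horospherical subgroup of $G$, then $\Gamma$ is an arithmetic lattice in $G$. More precisely, there exist
\begin{itemize}
\item a global field $K$ that is dense in $F$, and
\item an isotropic $K$-form of the adjoint group $G^{\mathrm{ad}}$,
\end{itemize}
such that the image of $\Gamma$ is commensurable with $G^{\mathrm{ad}}(A)$.
\end{thm}

\begin{cor}\label{two}
For $G$ as in Theorem~\ref{main}, a group generated by lattices in two opposite horospherical subgroups is either nondiscrete or an arithmetic lattice.
\end{cor}

The group $U(A)$ has uncountably many subgroups of finite index, and only countably many of them contain some $U(\ida)$. So Theorem~\ref{main} gives new information even inside a known arithmetic group.

\begin{cor}\label{noncong}
In the setting of Theorem~\ref{RV}, assume $G$ is not of type $G_2$ if $p=3$. Then any finite-index subgroups of $U(A)$ and $U^-(A)$ generate a finite-index subgroup of $G(A)$.
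\end{cor}

Section~\ref{reduction} derives these results from two theorems, which are proved in the remaining sections. We do not treat characteristic $2$, type $G_2$ in characteristic $3$, or products of several simple groups.

\begin{rem}
The idea that supplies the missing rational structure comes from Lifschitz and Witte \cite{LW}. To find the automorphisms of arithmetic lattices in certain unipotent groups, they recover multiplication by scalars from commutators. Centralizers detect the lines $Fv$, bilinearity compares the groups $A_v$ of scalars that keep $v$ in the lattice, and suitable spaces of commutators have finite codimension. In their work the ring of scalars is given. In Section~\ref{unip}, we use these devices to construct it. This is what allows us to handle $\PGL_3$ of a division algebra, the most delicate case.
\end{rem}

\begin{rem}
Several other ingredients are adapted from earlier work. The function $\Phi$ and the finiteness statements of Section~\ref{pairs} follow Benoist and Miquel \cite{BM}, who build on Selberg's method. Lemma~\ref{maximal} and Case~1 of Section~\ref{exist} are versions of Oh's reduction steps \cite{Oh}, \cite[\S5]{BM}. Building a rational form from an infinite subgroup of a Levi factor is an idea of Margulis (see \cite[\S4.4]{BM}). Lemma~\ref{form} uses the trace-field methods of Vinberg \cite{Vi} and Pink \cite{Pi}.

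For groups already known to be lattices, arithmeticity in positive characteristic is due to Venkataramana \cite{V1} (see also \cite{Ma}). For products of real and $p$-adic groups, see \cite{Oh2} and \cite[\S5.4]{BM}.
\end{rem}

\section{Reduction to good pairs of horospherical subgroups}\label{reduction}

The map $G(F)\to G^{\mathrm{ad}}(F)$ is proper, has finite kernel, and identifies the horospherical subgroups of the two groups. So we assume from now on that $G$ and $\Gamma$ satisfy the hypotheses of Theorem~\ref{main} and that \emph{$G$ is adjoint}. Topological terms applied to an $F$-group refer to its $F$-points.

\begin{notation}
Let $U$ and $U^-$ be opposite horospherical subgroups.
\begin{itemize}
\item $P$ and $P^-$ are their normalizers, $Z$ and $Z^-$ are their centers, $\uu$ and $\uu^-$ are their Lie algebras, and $L=P\cap P^-$.
\item Choose a maximal torus $T$ of $L$ and a Borel subgroup of $P$ containing it, over $\Fb$. Then $\Theta$ is the set of simple roots that are not roots of $L$.
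\item The \emph{level} of a root is the sum of its coefficients on $\Theta$. This defines a grading $\g=\g_{-s}\oplus\dots\oplus\g_s$ of $\Lie G$ over $F$, with $\g_s\ne0$. We put $W=\g_1$.
\end{itemize}
\end{notation}

\begin{rem}\label{facts}
We use the following standard facts. The first two depend on our assumptions on $p$ \cite{ABS}.
\begin{enumerate}
\item $W$ generates $\uu$, and the center of $\uu$ is $\g_s=\Lie Z$. The $L$-module $\g_s$ is absolutely irreducible.
\item Over $\Fb$, we have $W=\bigoplus_{\alpha\in\Theta}W_\alpha$, where the $W_\alpha$ are irreducible, pairwise nonisomorphic $L$-modules. The action of $L$ on $W$ is faithful, and $\g_{-1}$ is dual to $W$.
\item If $U'$ is horospherical, then $U'\cap P$ is a connected, split unipotent $F$-group, and $(U'\cap P)U$ is horospherical \cite[\S\S3--4]{BT1}.
\item If $s\le2$, there is a canonical $L$-equivariant isomorphism of varieties $\exp\colon\uu\to U$, with $e^Xe^Y=e^{X+Y+[X,Y]/2}$. (The set $\exp W$ consists of the elements inverted by the involution that acts by $(-1)^i$ in level $i$.) The commutator of $e^X$ and $e^Y$ is $e^{[X,Y]}$, and $1/2\in\F_p$. Therefore, the logarithm of any subgroup of $U(F)$ is a Lie subring of $\uu$.
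\end{enumerate}
Note that $s\le2$ implies $|\Theta|\le2$.
\end{rem}

\begin{defn}
\begin{itemize}
\item As in \cite{BM}, an $F$-subgroup $N$ of $G$ is \emph{$\Gamma$-compact} if $\Gamma\cap N$ is cocompact in $N$.
\item A \emph{$\Gamma$-pair} is a pair $(U,U^-)$ of opposite, $\Gamma$-compact horospherical subgroups. For such a pair, we write
\[ \Lambda=\Gamma\cap U,\qquad \Lambda^-=\Gamma\cap U^-,\qquad H=\Gamma\cap L. \]
\item A $\Gamma$-pair is \emph{good} if $s\le2$ and $H$ has unbounded image in $\GL(W')$, for every nonzero $L$-invariant $F$-subspace $W'$ of $W$.
\end{itemize}
By duality, if $(U,U^-)$ is good, then so is $(U^-,U)$.
\end{defn}

\begin{thm}\label{goodexists}
There is a good $\Gamma$-pair.
\end{thm}

\begin{thm}\label{goodarith}
Let $(U,U^-)$ be a good $\Gamma$-pair. Then there exist
\begin{itemize}
\item a global field $K$ that is dense in $F$,
\item a $K$-form of $G$ for which $P$ and $P^-$ are defined over $K$, and
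\item a nonzero ideal $\ida$ of $A$,
\end{itemize}
such that $U(\ida)\cup U^-(\ida)\subset\Gamma\subset G(K)$.
\end{thm}

\begin{proof}[\bf Proof of Theorem~\ref{main}]
Apply these two theorems, and lift $U$, $U^-$, and $L$ to the simply connected cover $\widetilde G$ of the $K$-form. After shrinking $\ida$, the subgroup $\Delta=\langle U(\ida),U^-(\ida)\rangle$ of $\widetilde G(A)$ maps into $\Gamma$. It is normalized by $L(A)$.

Choose opposite minimal parabolic $K$-subgroups of $P$ and $P^-$. Their unipotent radicals are semidirect products of subgroups of $L$ with $U$ and $U^-$, so $\Delta\,L(A)$ contains a congruence subgroup of each. By Theorem~\ref{RV}, it has finite index in the lattice $\widetilde G(A)$. The Margulis Normal Subgroup Theorem \cite[Chap.~VIII]{Ma} then shows that its infinite normal subgroup $\Delta$ also has finite index.

The image of $\widetilde G(A)$ in $G$ is a lattice commensurable with $G(A)$ \cite[\S I.3.2]{Ma}. The discrete group $\Gamma$ contains a finite-index subgroup of this lattice, so it is commensurable with it.
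\end{proof}

\begin{proof}[\bf Proof of Corollaries~\ref{two} and~\ref{noncong}]
Lattices in $U$ and $U^-$ are Zariski dense (Lemma~\ref{chabauty}), and $U$ and $U^-$ generate $G$. So Theorem~\ref{main} implies Corollary~\ref{two}. Corollary~\ref{noncong} follows, because $U(A)$ and $U^-(A)$ are lattices and $G(A)$ is discrete.
\end{proof}

Here is an outline of the rest of the paper. For a good pair, we find an infinite discrete ring of scalars. It comes from the commutator pairing if $|\Theta|=2$, and from the center of the ring generated by $H$ if $|\Theta|=1$. Some Bruhat coordinate of every generic element of $\Gamma$ lies in the fraction field of this ring, and this forces $\Gamma$ into a $K$-form. To find a good pair, we start with a $\Gamma$-compact horospherical subgroup of largest dimension. Elements of $H$ then come either from unipotent subgroups or from a compactness argument. Both methods fail for the Borel subgroup of $\PGL_3$ and its analogues over division algebras. There we combine the ring of scalars with van der Waerden's theorem.

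\section{Lattices in unipotent groups}\label{unip}

\begin{lem}\label{stab}
Let $\Lambda$ be a discrete, cocompact subgroup of a locally compact group $N$ that acts continuously on a Hausdorff space. If the orbit $\Lambda x$ has finite intersection with every compact set, then $\Lambda\cap N_x$ is cocompact in the stabilizer $N_x$.
\end{lem}

\begin{proof}
Write $N=\Lambda C$ with $C$ compact. If $\lambda c\in N_x$, then $\lambda^{-1}x\in Cx$. So $\lambda$ lies in one of finitely many cosets $(\Lambda\cap N_x)\lambda_i$.
\end{proof}

There are two immediate consequences. If a continuous homomorphism maps $\Lambda$ into a discrete subgroup, then $\Lambda$ meets its kernel cocompactly. Also, the centralizer of a subset of $\Gamma$ in a $\Gamma$-compact group is $\Gamma$-compact, since in a linear group it is the centralizer of a finite subset.

The second part of the next lemma is a form of Chabauty's compactness criterion.

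\begin{lem}\label{chabauty}
Let $N$ be a connected, split unipotent $F$-group.
\begin{enumerate}
\item Every lattice in $N$ is cocompact and Zariski dense.
\item Let $\Lambda_k$ be lattices of bounded covolume that all meet a fixed identity neighborhood trivially. After passing to a subsequence, there is a lattice $\Lambda_\infty$, each of whose elements is the limit of a sequence $\lambda_k\in\Lambda_k$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $N(F)$ as the union of compact, open pro-$p$ subgroups $B_0\subset B_1\subset\cdots$.

(1) For a discrete subgroup $\Lambda$, the measure of $\Lambda\backslash\Lambda B_j$ is $\operatorname{vol}(B_j)/|\Lambda\cap B_j|$. These numbers increase to the covolume, and their ratios are powers of $p$. If they are bounded, they are eventually constant, so $\Lambda B_j=N(F)$ for some $j$. If $\Lambda$ had a proper Zariski closure $N'$, then the affine variety $N/N'$ would give a nonconstant polynomial that is bounded on $N(F)\cong F^{\dim N}$. This is impossible.

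(2) We may assume $\Lambda_k\cap B_0=1$. For each $j$, the finite groups $\Lambda_k\cap B_j$ have at most one point in each coset of $B_0$. Along a subsequence, they converge to a group of the same order. Diagonalize, and let $\Lambda_\infty$ be the union of the limits. The formula in (1) bounds its covolume.
\end{proof}

In particular, the center of a $\Gamma$-compact horospherical subgroup is $\Gamma$-compact.

\begin{lem}\label{ring}
Let $A_0$ be an infinite, discrete subring of $F$. Its fraction field $K_0$ is a global field, and $A_0$ is integral at every place other than $\infty$. Every discrete $A_0$-submodule $M$ of a finite-dimensional $F$-vector space is finitely generated.
\end{lem}

\begin{proof}
Choose $a\in A_0$ with $|a|>1$. Then $F$ is finite over $F_1=\F_p((a^{-1}))$, in which $\F_p[a]$ is a lattice. Choose, inside $M$, an $F_1$-basis of $F_1M$. Its $\F_p[a]$-span is cocompact in $F_1M$, so it has finite index in $M$. Thus $M$ is finitely generated over $\F_p[a]$, and $M\otimes_{\F_p[a]}F_1\to F_1M$ is injective. Taking $M=A_0$, we see that $A_0$ is finite over $\F_p[a]$ and that $K_0\otimes_{\F_p(a)}F_1$ is a field. So $\infty$ is the only pole of $a$.
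\end{proof}

\subsection{Using commutators to construct a ring of scalars}

The next result is a relative of Freiman's theorem for function fields \cite{CZ}, but its proof needs only a finite-codimension argument.

\begin{prop}\label{product}
Let $X$ and $Y$ be lattices in $(F,+)$ that contain $1$. If the additive group $E$ generated by $XY$ is discrete, then $X$ and $Y$ are both commensurable with a discrete, cocompact subring of $F$.
\end{prop}

\begin{proof}
Both $X$ and $Y$ have finite index in $E$. The set of $a\in F$ for which $(aE+E)/E$ is finite is a ring. It contains $X$, because $XY\subset E$, and similarly it contains $Y$. Hence it contains $E$.

Write $E=Y+\Sigma$ with $\Sigma\subset E$ finite. By the preceding paragraph, $X'=\{x\in X\mid x\Sigma\subset E\}$ has finite index in $X$. We have $X'E\subset E$. So the ring $\{a\in F\mid aE\subset E\}$ lies between $X'$ and $E$.
\end{proof}

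\begin{notation}
Suppose $s\le2$ and $\Lambda$ is a lattice in $U$. We let $\LL=\log\Lambda$, and let $\Lambda_W$ be its projection to $W$. By Lemma~\ref{stab}, $\LL\cap\g_2$ is a lattice in $\g_2$, so $\Lambda_W$ is a lattice in $W$. For $X\subset W$, put $X^\perp=\{v\in W\mid [X,v]=0\}$.
\end{notation}

\begin{lem}\label{lines}
If $s=2$ and $\Theta=\{\alpha,\beta\}$, then $v^{\perp\perp}=Fv$ for all $v$ in a dense Zariski open subset of $W$.
\end{lem}

\begin{proof}
We may work over $\Fb$. For $v=(x,y)$ and $v'=(x',y')$ in $W_\alpha\oplus W_\beta$, we have $[v,v']=x\cdot y'-x'\cdot y$, where $x\cdot y=[x,y]$. Both $\alpha$ and $\beta$ have coefficient $1$ in the highest root, so there are four possibilities. In each, let $v$ be generic and let $v'\in v^{\perp\perp}$.

In type $A_n$, the product is multiplication of rectangular matrices. Then $v^\perp$ contains $(xd,dy)$ for every square matrix $d$ of the middle size. So $xdy'=x'dy$ for all $d$. This means $x\otimes y'=x'\otimes y$, so $v'$ is a multiple of $v$.

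In type $D_n$ with the two spin nodes, the product is $x\wedge y$ on $\Fb^{\,n-1}$. Then $v^\perp$ contains $(y,0)$, $(0,x)$, and $v$. The first two give $y'=cy$ and $x'=c'x$, and the third gives $c=c'$.

In type $D_n$ with the first node and a spin node, $x\in\Fb^{\,n-1}$, $y$ is an alternating matrix, and $x\cdot y=yx$. Then $v^\perp$ contains every $(0,y_1)$ with $y_1x=0$, so $x'$ is a multiple of $x$. Subtracting a multiple of $v$, assume $x'=0$. Then $y'$ annihilates the projection of $v^\perp$ to $W_\alpha$. This projection has codimension at most one, because the vectors $y_1x$, for arbitrary alternating $y_1$, fill a hyperplane. As $y'$ is alternating, $y'=0$.

In type $E_6$, the product is the triality pairing, that is, octonion multiplication. Take $v=(1,1)$. Then $v^\perp=\{(d,d)\}$, so $dy'=x'd$ for all $d$, and $x'=y'$ is a scalar. Since $[v,W]=\g_2$, the dimension of $v^{\perp\perp}$ is upper semicontinuous near this $v$, which gives the generic statement.
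\end{proof}

\begin{prop}\label{scalars}
Suppose $s=2$, $|\Theta|=2$, and $\Lambda$ is a lattice in $U$. Then there exist a discrete, cocompact subring $A_0$ of $F$ and a basis $e_1,\dots,e_n$ of $W$, such that $\Lambda_W$ is a finite-index subgroup of $\bigoplus A_0e_i$.
\end{prop}

\begin{proof}
For $v\in\Lambda_W$, the map $[v,\cdot\,]$ takes $\Lambda_W$ into the discrete group $\LL\cap\g_2$. So $\Lambda_W$ meets $v^\perp$ in a lattice. Applying the same reasoning to a basis of $v^\perp$ chosen in $\Lambda_W$, we see that $\Lambda_W$ meets $v^{\perp\perp}$ in a lattice. Hence, if $v\neq0$ belongs to the open set $O$ of Lemma~\ref{lines}, then
\[ A_v=\{a\in F\mid av\in\Lambda_W\} \]
is a lattice in $F$ that contains $1$.

Fix one such vector $v_0$, and let $O'=\{v\in O\mid [v_0,v]\ne0\}$. For $v\in O'\cap\Lambda_W$, we have $A_{v_0}A_v[v_0,v]\subset\LL\cap\g_2$. By Proposition~\ref{product}, all these groups $A_v$ are commensurable with $A_{v_0}$, and hence with a single discrete, cocompact ring $A_0$. Let $K_0$ be its fraction field.

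Choose a basis $e_1,\dots,e_n$ in $O'\cap\Lambda_W$. The lattice $\bigoplus A_{e_i}e_i$ has finite index in $\Lambda_W$, so $\Lambda_W$ is commensurable with $\bigoplus A_0e_i$. For $v\in O'\cap\Lambda_W$, some nonzero $a\in A_0\cap A_v$ therefore has $av\in\bigoplus A_0e_i$. By Zariski density, every element of $\Lambda_W$ is a difference of two such vectors $v$. So $\Lambda_W\subset\bigoplus K_0e_i$, and it remains only to divide the basis by a common denominator.
\end{proof}

\section{Finiteness properties of $\Gamma$-pairs}\label{pairs}

For $q\in P$, let $\delta(q)=\det(\Ad q|_\uu)$. If $U$ is $\Gamma$-compact, then $|\delta|=1$ on $\Gamma\cap P$, because this group normalizes a lattice in $U$.

\begin{prop}\label{cusps}
Let $U$ be a $\Gamma$-compact horospherical subgroup of dimension $d$, and let $e$ span the line $\bigwedge^d\uu$ in $\bigwedge^d\g$. For every $c$, the set $\{\gamma\in\Gamma\mid\|\gamma e\|\le c\}$ is a finite union of cosets $\gamma(\Gamma\cap P)$.
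\end{prop}

\begin{proof}
Suppose it contains a sequence $\gamma_k$ in distinct cosets. Since $G(F)/P(F)$ is compact, we may assume $\gamma_k=g_kq_k$, with $g_k\to g$ and $q_k\in P$. Then $|\delta(q_k)|$ is bounded. So the lattices $q_k(\Gamma\cap U)q_k^{-1}$ have bounded covolume. They lie in $g_k^{-1}\Gamma g_k$, so Lemma~\ref{chabauty} provides a limit lattice $\Lambda_\infty$.

For $\Sigma\subset\Lambda_\infty$, the conjugates of $U$ that contain $\Sigma$ form a Zariski closed subset of $G/P$. Since $\Lambda_\infty$ is Zariski dense in $U$, there is a finite $\Sigma$ that lies in no conjugate other than $U$. Each element of $g\Sigma g^{-1}$ is a limit of elements of $\Gamma\cap\gamma_kU\gamma_k^{-1}$. As $\Gamma$ is discrete, $g\Sigma g^{-1}\subset\gamma_kU\gamma_k^{-1}$ for large $k$. Then $\gamma_kP=gP$ for all large $k$, a contradiction.
\end{proof}

\begin{cor}\label{intersect}
If $U$ and $U'$ are $\Gamma$-compact horospherical subgroups, then $U'\cap P$ and $(U'\cap P)U$ are $\Gamma$-compact.
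\end{cor}

\begin{proof}
For the first group, apply Lemma~\ref{stab} to the action of $U'$ on $\bigwedge^d\g$ modulo scalars of absolute value $1$. For the second, note that if $N_1$ normalizes $N_2$ and both are $\Gamma$-compact, then $\Gamma$ meets $N_1(F)N_2(F)$ cocompactly. Here, and in the similar products below, $N_1\cap N_2$ is split unipotent, so $N_1(F)N_2(F)=(N_1N_2)(F)$.
\end{proof}

\begin{notation}
Let $(U,U^-)$ be a $\Gamma$-pair.
\begin{itemize}
\item $\Omega=ULU^-$ is the Zariski open set of all $g$ such that $gU^-g^{-1}$ is opposite to $U$. For $g\in\Omega$, its components in $U$ and $L$ are $u(g)$ and $\ell(g)$.
\item $\Phi(g)$ is the determinant of the composite of $\Ad g\colon\uu^-\to\g$ with the projection to $\uu^-$ along $\Lie P$. This is a regular function on $G$, and $\Phi(g)=\delta(\ell(g))^{-1}$ on $\Omega$.
\item $S$ is the identity component of the Zariski closure of $H$.
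\end{itemize}
\end{notation}

\begin{prop}\label{finite}
Let $(U,U^-)$ be a $\Gamma$-pair.
\begin{enumerate}
\item $\Lambda H$ has finite index in $\Gamma\cap P$, and $H\Lambda^-$ has finite index in $\Gamma\cap P^-$.
\item For every $c$, the set $\{\gamma\in\Gamma\cap\Omega\mid|\Phi(\gamma)|\le c\}$ is a finite union of sets $\Lambda\gamma H\Lambda^-$. In particular, $|\Phi|$ has a positive lower bound on $\Gamma\cap\Omega$.
\item Let $\gamma\in\Gamma\cap\Omega$, $u=u(\gamma)$, and $\ell=\ell(\gamma)$. There is a finite-index subgroup $H_\gamma$ of $H$, such that $uhu^{-1}h^{-1}\in\Lambda$ and $\ell^{-1}h\ell\in H$, for all $h\in H_\gamma$.
\item $S$ is normal in $L$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $e^-$ span $\bigwedge^d\uu^-$. For $\gamma\in\Gamma\cap\Omega$, we have $\gamma e^-=\Phi(\gamma)\,u(\gamma)e^-$. Left multiplication by $\Lambda$ brings $u(\gamma)$ into a fixed compact set. By Proposition~\ref{cusps}, the set in (2) is therefore a finite union of double cosets $\Lambda\gamma(\Gamma\cap P^-)$.

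For $c=1$, this set contains $\Gamma\cap P$. If two elements $\gamma_1,\gamma_2$ of $\Gamma\cap P$ are in the same double coset, then $\gamma_2\in\Lambda\gamma_1H=\gamma_1\Lambda H$. This and the symmetric statement prove (1), and (2) follows.

For (3), apply (1) to the $\Gamma$-pair formed by $U$ and $\gamma U^-\gamma^{-1}=uU^-u^{-1}$. It shows that $u^{-1}\Gamma u\cap L$, like $H$, has finite index in the projection of $\Gamma\cap P$ to $L$. So $uhu^{-1}\in\Gamma$ for all $h$ in a finite-index subgroup of $H$. For these $h$, the element $\gamma^{-1}uhu^{-1}\gamma$ lies in $\Gamma\cap P^-$ and projects to $\ell^{-1}h\ell$. By (1), this projection is in $H$ on a further subgroup of finite index.

Thus $\ell(\Gamma\cap\Omega)$ normalizes $S$. This set is Zariski dense in $L$, which proves (4).
\end{proof}

\section{Arithmeticity of good pairs}

\begin{lem}\label{expand}
Let $(U,U^-)$ be good. For $h\in H$, let $W_h$ be the largest $h$-invariant subspace of $W$ on which all eigenvalues have absolute value greater than $1$.
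\begin{enumerate}
\item The subspaces $W_h$ span $W$.
\item There is a finite subset of $\Lambda_W$ whose $H$-translates generate a cocompact subgroup of $W$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $W'$ be their sum. Since $W_{h^k}=W_h$ for $k\geq1$, Proposition~\ref{finite}(3) shows that $W'$ is invariant under $\ell(\Gamma\cap\Omega)$, and hence under $L$. On $W/W'$, every eigenvalue of every $h\in H$ has absolute value at most $1$. Because $S$ is normal in $L$, this quotient is a semisimple module for $H\cap S$ over $\Fb$. On each irreducible summand the traces are bounded, so the group is bounded, by Burnside's theorem. As $W/W'$ is isomorphic to an $L$-submodule of $W$, it must be zero.

(2) Choose $h_1,\dots,h_r$ with $W=\sum W_{h_i}$, and a compact, open subgroup $B$ with $\Lambda_W+B=W$. Let $M$ be generated by the $H$-translates of the finite set $\Lambda_W\cap(B+\sum h_iB)$. Then $h_iB\subset M+B$, so $h_i(M+B)\subset M+B$. Hence $M+B$ contains each $W_{h_i}$, and equals $W$.
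\end{proof}

\begin{lem}\label{form}
Let $K_0$ be a subfield of $F$, and let $K$ consist of the elements of $F$ that are purely inseparable over $K_0$. Suppose $f$ is a nonconstant regular function on $\Omega$ with $f(\Gamma\cap\Omega)\subset K_0$. Then $G$ has a $K$-form with $\Gamma\subset G(K)$.
\end{lem}

\begin{proof}
Let $\kappa(g)=\tr\Ad g$.

\Step{1}{We have $\kappa(\Gamma)\subset K$.}
Let $\sigma$ be any field automorphism of $\Fb$ over $K_0$, and let $J$ be the Zariski closure of $\{(\gamma,\sigma\gamma)\mid\gamma\in\Gamma\}$ in $G\times{}^\sigma G$. It projects onto both factors. It is a proper subgroup, because $f(\gamma)=({}^\sigma\!f)(\sigma\gamma)$ on $\Gamma\cap\Omega$. Since $G(\Fb)$ is simple, both projections are bijective, so they are isogenies of simple groups.

Under our assumptions on $p$, each of them is the composite of a central isogeny and a power of Frobenius \cite[\S3]{BT2}. So there is an integer $m=m(\sigma)$ with $\sigma(\kappa(\gamma))=\kappa(\gamma)^{p^m}$ for all $\gamma$. The infinite set $\kappa(\Gamma)$ contains an element $t$ that is transcendental over $\F_p$. No $\sigma$ sends $t$ to $t+1$, so $t$ is algebraic over $K_0$. Then each $\sigma$-orbit of $t$ is finite, so $m(\sigma)=0$. Thus every $\sigma$ fixes $\kappa(\Gamma)$ pointwise, as required.

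\Step{2}{Construction of the form.}
Let $\mathcal O=\{\varphi\in F[G]\mid\varphi(\Gamma)\subset K\}$. By Zariski density, $F\otimes_K\mathcal O$ embeds in $F[G]$. Its image is a subalgebra that is invariant under inversion and under left and right translations by $\Gamma$, hence by $G$. So it is $F[G/N]$ for a normal subgroup scheme $N$. It contains the nonconstant function $\kappa$, so $N$ is infinitesimal.

Suppose $N\ne1$. Then $\Lie N$ is a nonzero $G$-invariant ideal of $\g$. Since $G$ is adjoint, this ideal contains a root vector $e_\alpha$ over $\Fb$. So it contains $h_\alpha=[e_\alpha,e_{-\alpha}]$, normalized so that $d\alpha(h_\alpha)=2\ne0$. As $\kappa$ is $N$-invariant, for all $t\in T$ we have
\[ 0=\tr(\Ad t\,\ad h_\alpha)=\sum_\beta d\beta(h_\alpha)\,\beta(t). \]
This contradicts the independence of characters. Hence $F\otimes_K\mathcal O=F[G]$. The comultiplication takes $\mathcal O$ to functions that are $K$-valued on $\Gamma\times\Gamma$, that is, into $\mathcal O\otimes_K\mathcal O$. So $\mathcal O$ defines the desired form.
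\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{goodarith}]
\mbox{}

\Step{1}{There is an infinite discrete ring $A_0\subset F$, such that the $A_0$-module generated by $\Lambda_W$ is discrete and the fraction field $K_0$ satisfies the hypothesis of Lemma~\ref{form}.}

Assume first that $|\Theta|=2$. Take $A_0$ and $e_1,\dots,e_n$ from Proposition~\ref{scalars}. In this basis, $H$ acts by matrices over $K_0$. Let $x(g)$ be the $W$-component of $\log u(g)$. For $\gamma\in\Gamma\cap\Omega$, Proposition~\ref{finite}(3) gives
\[ (1-h)\,x(\gamma)\in\Lambda_W\qquad\text{for all }h\in H_\gamma. \]
The space of $S$-fixed vectors is $L$-invariant, and $H$ acts on it through a finite group, so it is zero. Hence $x(\gamma)$ is the unique solution of a linear system over $K_0$. We may take $f$ to be any coordinate of $x$.

Now assume $|\Theta|=1$, so $W$ is absolutely irreducible. Let $R_0$ and $E$ be the spans of $H\cap S$ in $\End(W)$ over $\F_p$ and $F$, respectively. The ring $R_0$ is infinite. It is discrete, because it preserves $\Lambda_W$. Since $S$ is normal in the connected group $L$, the $S$-module $W\otimes\Fb$ is isotypic, so $E$ is central simple over $F$. Also, $E\neq F$, because a group of scalars that preserves a lattice is bounded.

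It follows that $R_0$ is a prime ring with a polynomial identity, and that its center $A_0$ lies in $F$. Posner's theorem \cite[Thm.~1.7.9]{Ro} says that the central localization $E_0=K_0R_0$ of such a ring is a finite-dimensional central simple $K_0$-algebra. So $A_0$ is infinite, and the surjection $F\otimes_{K_0}E_0\to E$ is an isomorphism.

Any finite-index subgroup of $H\cap S$ spans $E$ over $F$, and therefore spans $E_0$ over $K_0$. By Proposition~\ref{finite}(3), $\ell(\Gamma\cap\Omega)$ normalizes $E_0$. Let $f(g)$ be a matrix coefficient of conjugation by $\ell(g)$ on $E$, in a basis of $E_0$. Since $E$ is not commutative, some such coefficient is nonconstant.

\Step{2}{The $K$-structure.}
Let $K$ and the $K$-form be given by Lemma~\ref{form}. By Lemma~\ref{ring}, $K_0$ is a global field, so its finite purely inseparable extensions are the fields $K_0^{1/p^m}$. Only finitely many of these lie in $F$, because its valuation is discrete. So $K$ is a global field, and $A_0\subset A$.

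The groups $U$ and $U^-$ are Zariski closures of subsets of $G(K)$. So $P$ and $P^-$ are defined over the perfect closure of $K$. They are also defined over $F$, and hence over $K$. Thus $L$, the grading, and $\exp$ are defined over $K$. Since $\Lambda_W\subset W(K)$ is cocompact in $W(F)$, the field $K$ is dense in $F$.

By Step~1 and Lemma~\ref{ring}, $M=A\Lambda_W$ is a finitely generated, $H$-invariant $A$-submodule of $W(K)$ that spans $W$. Its dual gives a module with the same properties in $\g_{-1}(K)$. The next step uses only these properties of $M$, so it applies to $U^-$ as well.

\Step{3}{$\Lambda$ contains some $U(\ida)$.}
Let $R$ be the group ring $\F_p[H]$. By Lemma~\ref{expand}(2), there is a finite set $\Sigma\subset\LL$, such that $R\Sigma$ has cocompact projection to $W$. After multiplying $M$ by a scalar, we may assume that $\Sigma$ lies in $\mathfrak M=M\oplus[M,M]$. This is an $H$-invariant Lie ring, and a lattice in $\uu$.

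The Lie ring $\LL\cap\mathfrak M$ contains $R\Sigma$, so its projection $M'$ to $W$ is cocompact. It also contains $[M',M']$. This is cocompact in $\g_2$, because it contains $\sum[v_i,M']$ for a basis $v_i\in M'$ of $W$. Therefore $\LL\cap\mathfrak M$ has finite index in $\mathfrak M$, and $\LL\cap M$ has finite index in $M$.

Let $I$ be the annihilator in $R$ of $M/(\LL\cap M)$. The ring $R/I$ is finite, so $H$ acts on $W/IW$ through a finite group. By Lemma~\ref{expand}(1), $IW=W$. Thus $IM$ is an $A$-submodule of $M$ that spans $W$, so it contains $aM$ for some nonzero $a\in A$. As $IM\subset\LL$, we conclude that $\LL\supset aM\oplus a^2[M,M]$. The right side contains $\log U(\ida)$ for some nonzero $\ida$.
\end{proof}

\section{Existence of good pairs}\label{exist}

Call a $\Gamma$-compact horospherical subgroup \emph{largest} if its dimension is as large as possible. By hypothesis and Lemma~\ref{chabauty}, such subgroups exist.

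\begin{lem}\label{maximal}
Let $U$ and $U'$ be largest, with normalizers $P$ and $P'$. For any maximal torus of $P\cap P'$ over $\Fb$, the Levi subgroups of $P$ and $P'$ that contain it are equal. Furthermore, some $\Gamma$-conjugate of $U$ is opposite to $U$.
\end{lem}

\begin{proof}
Corollary~\ref{intersect} and maximality give $U'\cap P\subset U$ and $U\cap P'\subset U'$. So no root of either Levi subgroup is a root of the other unipotent radical. This proves the first assertion. By Zariski density, we may choose $w\in\Gamma$ so that $P$ and $wPw^{-1}$ contain opposite Borel subgroups. Having a common Levi subgroup, they are opposite.
\end{proof}

Fix a largest $U$ and an element $w\in\Gamma$, such that $U^-=wUw^{-1}$ is opposite to $U$.

\begin{lem}\label{eta}
There is an $F$-cocharacter $\eta$ of the center of $L$ with the following properties.
\begin{enumerate}
\item Every root of $U$ has $\eta$-weight $0$, $1$, or $2$. The roots of weight $2$ are exactly those of $Z$.
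\item The centralizer $C$ of $Z^-$ in $U$ is the product of the root groups of weight $0$ in $U$.
\item Some $n\in G(\Fb)$ normalizes $L$ and acts on cocharacters of its center by $\mu\mapsto\mu-\langle\theta,\mu\rangle\eta$, where $\theta$ is the highest root.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a nontrivial $z\in\Gamma\cap Z$. The roots of levels $0$ and $\pm s$ define a reductive subgroup, in which $LZ$ is a parabolic subgroup with abelian unipotent radical. By a theorem of Richardson, R\"ohrle, and Steinberg \cite{RRS}, each $L(\Fb)$-orbit in such a radical contains a product of root elements for mutually orthogonal long roots. So we may choose $T$ so that $z$ is a product of nontrivial root elements, for orthogonal long roots $\beta_1,\dots,\beta_r$ of level $s$. Put $\eta=\sum\beta_i^\vee$.

The rank-one subgroups for the $\beta_i$ commute. Computing in them gives $z=vnv'$, where $v,v'\in Z^-(\Fb)$ and $n$ represents the product of the reflections in the $\beta_i$. Apply Lemma~\ref{maximal} to $U^-$ and $zU^-z^{-1}$, with the torus $vTv^{-1}$. It shows that $n$ normalizes $L$.

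Since $\g_s$ is irreducible, every root of level $s$ agrees with $\theta$ on the center of $L$. This gives the formula in (3), which shows that $\eta$ is central in $L$. Also, all roots of level $s$ have weight $\langle\beta_1,\eta\rangle=2$. The map in (3) preserves the quadratic form $\mu\mapsto\sum_\varphi\langle\varphi,\mu\rangle^2$, where $\varphi$ runs over all roots. So $\eta$ is the unique central cocharacter that is orthogonal to the central cocharacters killed by $\theta$ and has $\langle\theta,\eta\rangle=2$. This description is Galois invariant, so $\eta$ is defined over $F$.

Let $\varphi$ be a root of level $i>0$. No $\varphi+\beta_j$ is a root, so each $\langle\varphi,\beta_j^\vee\rangle\ge0$. The root $n\varphi$ has level $i-s\langle\varphi,\eta\rangle\ge-s$. This proves (1).

If $\varphi$ has weight $0$ and $\beta$ has level $s$, then $\varphi-\beta$ has weight $-2$ and level greater than $-s$, so it is not a root. If $\varphi$ has positive weight, then some $\langle\varphi,\beta_j^\vee\rangle>0$, so the root groups of $\varphi$ and $-\beta_j$ do not commute. Since $C$ is normalized by $T$, this proves (2).
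\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{goodexists}]
Let $\eta$, $C$, and $n$ be as in Lemma~\ref{eta}.

\Case{1}{Assume $C\ne1$.}
Let $C^-$ be the centralizer of $Z$ in $U^-$. Both $C$ and $C^-$ are $\Gamma$-compact, by Lemmas~\ref{stab} and~\ref{chabauty}. They are opposite horospherical subgroups of the centralizer $L_1$ of $\eta$. So they generate a nontrivial, semisimple, normal subgroup $S_1$ of $L_1$. This subgroup centralizes $Z$. Let $V$ and $V^-$ be the horospherical subgroups given by the roots of positive and negative weight. Then $U=C\ltimes V$. We show that $(V,V^-)$ is a good $\Gamma$-pair.

Let $\Delta$ be the projection of $\Gamma\cap(S_1\ltimes V)$ to $S_1$. It is Zariski dense in $S_1$. Let $B$ be a compact, open pro-$p$ subgroup of $S_1(F)$. Each element of $B\ltimes V(F)$ lies in a compact subgroup, so it has finite order if it belongs to $\Gamma$. Therefore $\Delta\cap B$ consists of elements of $p$-power order, and its Zariski closure is unipotent. Since $\Delta$ commensurates $\Delta\cap B$, the identity component of this closure is normal in $S_1$, and hence trivial. So $\Delta$ is discrete. Lemma~\ref{stab}, applied to $U\to C$, now shows that $V$ is $\Gamma$-compact. The same holds for $V^-$.

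Levels with respect to $V$ are at most $2$, by Lemma~\ref{eta}(1). Let $W_1$ be the part of level one. Suppose $\Gamma\cap L_1$ is bounded on a nonzero $L_1$-invariant subspace $W'$ of $W_1$. Then $C$ and $C^-$ are bounded on $W'$, so they act trivially, and so does $S_1$. If $W'\ne W_1$, then $W'$ is one of two irreducible summands, and the bracket embeds the other in $\operatorname{Hom}(W',\Lie Z)$. Either way, $S_1$ acts trivially on $W_1$. This contradicts Remark~\ref{facts}(2).

\medskip
In the remaining cases $C=1$. Then every root of $U$ has positive weight, so $s\le2$ and $nUn^{-1}=U^-$.

\Case{2}{Assume $C=1$, and that some $\Gamma$-conjugate $U'$ of $U$ is neither equal nor opposite to $U$.}
By Lemma~\ref{maximal}, $P$ and $P'$ share a Levi subgroup. So $P$ is not maximal over $\Fb$, and $\Theta=\{\alpha,\beta\}$. The nonzero weights of the center of $L$ on $\g$ are $\pm\alpha$, $\pm\beta$, and $\pm(\alpha+\beta)$. Denote the corresponding subgroups by $U_{\pm\alpha}$, $U_{\pm\beta}$, $Z$, and $Z^-$.

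The parabolic subgroups with a given Levi subgroup of this type correspond to the six chambers of the root system $A_2$. Inspecting them, we see that $(U'\cap P)Z$ is $U_\alpha Z$ or $U_\beta Z$. (These two groups are normal in $P$, so they do not depend on the choice of Levi subgroup.) Say it is $V=U_\alpha Z$. Then $V$ is a $\Gamma$-compact horospherical subgroup, and all six weight groups are defined over $F$.

By Corollary~\ref{intersect}, $U^-\cap N_G(V)=U_{-\beta}$ is $\Gamma$-compact. So the horospherical group $U_{-\beta}Z^-$ is $\Gamma$-compact, and then so is $U\cap N_G(U_{-\beta}Z^-)=U_\alpha$. Now $U''=U_{-\beta}V$ is a $\Gamma$-compact horospherical subgroup of the same dimension as $U$. The two maximal parabolic subgroups containing $N_G(U'')$ have unipotent radicals $V$ and $U_{-\beta}U_\alpha$, and both of these are $\Gamma$-compact.

By Lemma~\ref{maximal}, some $\Gamma$-conjugate of $U''$ is opposite to $U''$. It has the same property, and one of its two radicals, say $V^-$, is opposite to $V$. The Levi subgroup $L_1$ of the $\Gamma$-pair $(V,V^-)$ contains $U''\cap N_G(V^-)$, which is nontrivial and $\Gamma$-compact. So $\Gamma\cap L_1$ is infinite. The group $V$ is abelian, and $L_1$ acts faithfully and irreducibly on it. Since $\Gamma\cap L_1$ preserves a lattice in $V$, it is unbounded. Thus $(V,V^-)$ is good.

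\Case{3}{Assume $C=1$, and that any two distinct $\Gamma$-conjugates of $U$ are opposite.}
We show that $(U,U^-)$ itself is good. For $Y\in\Lambda\smallsetminus\{1\}$, the group $YU^-Y^{-1}$ is opposite to $U^-$, so
\begin{equation}\label{regular}
w^{-1}Y\in\Gamma\cap\Omega .
\end{equation}
Let $L^1=\{\ell\in L(F)\mid|\delta(\ell)|=1\}$. For $\ell\in L^1$, we have $w^{-1}\ell w\in P$ and $|\delta(w^{-1}\ell w)|=1$. So the function
\begin{equation}\label{height}
\psi(Y)=|\Phi(w^{-1}Y)|\qquad(Y\in U(F))
\end{equation}
is invariant under conjugation by $L^1$. It is continuous and vanishes at $1$. By Proposition~\ref{finite}(2), it is bounded away from $0$ on $\Lambda\smallsetminus\{1\}$. Hence all $L^1$-conjugates of $\Lambda$ meet a fixed identity neighborhood trivially. The same holds for $\Lambda^-$.

Suppose $H$ is bounded on an $F$-irreducible $L$-submodule $W'$ of $W$. We claim that every $F$-cocharacter $\chi$ of $[L,L]$ acts trivially on $W'$. Put $a_k=\chi(\pi^k)\in L^1$. By Lemma~\ref{chabauty}, along a subsequence $k\to+\infty$, the lattices $a_k^{-1}\Lambda a_k$ and $a_k^{-1}\Lambda^-a_k$ have limit lattices. These generate a Zariski dense subgroup $\Gamma_\infty$ of $G$.

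Each $g\in\Gamma_\infty\cap\Omega$ is a limit of elements $a_k^{-1}\gamma_ka_k$, with $\gamma_k\in\Gamma\cap\Omega$. Then $m_k=a_k^{-1}\ell(\gamma_k)a_k$ tends to $\ell(g)$, and $\Phi(\gamma_k)$ is bounded. By Proposition~\ref{finite}(2), the elements $a_km_ka_k^{-1}=\ell(\gamma_k)$ lie in finitely many cosets of $H$. So they are bounded on $W'$. The elements $\ell(g)$ span the algebra $E$ generated by $L$ in $\End(W')$. Hence conjugation by $a_k$ is bounded on $E$, along the subsequence. The same applies to $\chi^{-1}$, so $\chi$ has only the weight $0$ on $E$. Thus its image is central in the semisimple image of $[L,L]$ in $\GL(W')$, and the claim follows.

If $W'=W$, then $[L,L]$ is anisotropic and $\Theta$ is a single Galois orbit. This means that $G$ has $F$-rank one, which is false. So $\Theta=\{\alpha,\beta\}$, both summands are defined over $F$, and we may assume $W'=W_\alpha$.

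Since $P$ and $P^-$ are conjugate over $F$, some $n_0\in G(F)$ normalizes $L$ and conjugates $P$ to $P^-$. Then $n_0\in nL(\Fb)$. By Lemma~\ref{eta}(3), $n_0$ maps $W_\alpha$ to the dual $W_{-\beta}$ of $W_\beta$. Applying the claim to $n_0^{-1}\chi n_0$, we see that $\chi$ is also trivial on $W_\beta$. So $[L,L]$ is anisotropic, $P$ is a minimal parabolic $F$-subgroup, and the relative root system is $A_2$.

Anisotropic absolutely almost simple groups over $F$ and its finite extensions have inner type $A$ \cite{BrT}. So Tits' tables \cite{Ti} show that $G=\PGL_3(D)$, for a central division algebra $D$ over $F$. We may take $U$ and $U^-$ to be the upper and lower unitriangular groups. If $\diag(a,b,c)\in H$, then $|a|=|c|$, because $H$ preserves a lattice in $Z$. Also $|a|=|b|$, because $H$ is bounded on $W'$. So $H$ is relatively compact, and hence finite. This contradicts Proposition~\ref{A2} below.
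\end{proof}

\section{The group $\PGL_3(D)$}

\begin{prop}\label{A2}
Let $G=\PGL_3(D)$. Assume that
\begin{itemize}
\item the upper and lower unitriangular groups form a $\Gamma$-pair $(U,U^-)$,
\item $U^-=wUw^{-1}$ for some $w\in\Gamma$, and
\item any two distinct $\Gamma$-conjugates of $U$ are opposite.
\end{itemize}
Then $H$ is infinite.
\end{prop}

It would not be enough to find a diagonal matrix that preserves a lattice commensurable with $\Lambda$. A finite-index subgroup of that lattice can have infinitely many translates under the matrix. Instead, we locate a long, finite piece of an orbit inside $\Lambda$, and then transplant an identity from one fixed unitary group.

\begin{proof}
Suppose $H$ is finite. Write $(x,y,z)$ for $xE_{12}+yE_{23}+zE_{13}\in\uu$, so $W=\{(x,y,0)\}$. For $t\in F^\times$, let $\tau(t)$ be conjugation by $\diag(1,t^{-1},1)$. Then
\[ \tau(t)(x,y,z)=(tx,t^{-1}y,z). \]
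Extend $|\cdot|$ to $D$, and let $B_r=\{(x,y,z)\mid |x|\,|y|\le r,\ |z|\le r\}$. Since $\LL\cap\g_2$ is cocompact in $\g_2$, the elements of $\Lambda_W$ lift to elements of $\LL$ with $z$ uniformly bounded.

\Step{1}{Bruhat coordinates.}
Let $Y=\exp(x,y,z)$ be a nontrivial element of $\Lambda$, and let $c=z+xy/2$ be its corner entry. By \eqref{regular}, we may write $Y=\nu\mu\nu'$ uniquely, with $\nu,\nu'\in U^-$ and with $\mu\in\SL_3(D)$ antidiagonal. Matrix multiplication gives
\begin{equation}\label{mu}
\mu_{13}=c,\qquad \mu_{22}=1-yc^{-1}x,\qquad \mu_{31}=(xy-c)^{-1},
\end{equation}
together with $\nu_{21}=yc^{-1}$, $\nu_{31}=c^{-1}$, and $\nu_{32}=-c^{-1}x\mu_{22}^{-1}$. In particular, $c\ne0$, and
\begin{equation}\label{nu}
\nu(Y)=\exp\bigl(2x^{-1}E_{21}+2y^{-1}E_{32}\bigr)\qquad\text{if }z=0.
\end{equation}

Every element of $B_r$ is moved into a fixed compact set by some $\tau(t)$. So the function $\psi$ of \eqref{height} is bounded on $\exp B_r$. Since $H$ is finite and $w\Lambda w^{-1}=\Lambda^-$, Proposition~\ref{finite}(2) shows that $\Lambda\cap\exp B_r$ meets only finitely many double cosets $\Lambda^-Y\Lambda^-$. Hence, on the nontrivial elements of this set, both $\mu(Y)$ and the coset $\Lambda^-\nu(Y)$ take only finitely many values.

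\Step{2}{For every $r$, the following hold.}
\begin{enumerate}
\item[(a)] \emph{$z$ and $xy$ take finitely many values on $\LL\cap B_r$.}
\item[(b)] \emph{$xy\ne0$ for every nonzero $(x,y)\in\Lambda_W$.}
\item[(c)] \emph{$\Lambda_W\cap B_r$ meets only finitely many $\tau(F^\times)$-orbits.}
\end{enumerate}

Part (a) follows from \eqref{mu}. Suppose $v\in\Lambda_W$ violates (b). By Proposition~\ref{scalars}, $Fv\cap\Lambda_W$ is infinite. Its elements lift to a single set $B_{r'}$, so two of the lifts have the same $z$. Their difference is a nonzero element of $\LL$ with $c=0$, contrary to Step~1.

For (c), lift the nonzero elements of $\Lambda_W\cap B_r$ with $z$ bounded. There are finitely many values of $c$, so we may fix one. By Zariski density, choose $d_1,\dots,d_m\in\LL\cap\g_2$ so that the elements $(c+d_i)^{-1}$ span $D$ over $F$. Apply Step~1 to $(x,y,z+d_i)$, with a larger $r$. It shows that $y(c+d_i)^{-1}x$ takes finitely many values. So there are finitely many possibilities for the linear map $d\mapsto ydx$. Because $D\otimes_FD^{\mathrm{op}}\cong\End_F(D)$, this map determines the nonzero tensor $y\otimes x$, and hence the orbit of $(x,y)$.

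\Step{3}{For nonzero $v\in\Lambda_W$, the set $\mathcal T=\{t\mid\tau(t)v\in\Lambda_W\}$ lies in finitely many cosets of a cyclic group $\langle\varepsilon\rangle$, with $0<|\varepsilon|<1$.}
We may assume $\mathcal T$ is infinite. Let $M=\bigoplus A_0e_i$ be as in Proposition~\ref{scalars}, and let $K_0$ be the fraction field of $A_0$. Write $v=(x,y)$, and identify the plane $Fx\oplus Fy$ with the algebra $F\times F$, so that $\tau(t)v=(t,t^{-1})$.

Choose $t_1\in\mathcal T\smallsetminus\{\pm1\}$, and put $e=(t_1,t_1^{-1})$. Vectors of $K_0M$ that are independent over $K_0$ are independent over $F$. So $K_0M$ meets the plane in $K'=K_0+K_0e$. Choose $t_2\in\mathcal T\smallsetminus\{\pm1,\pm t_1\}$, and write $(t_2,t_2^{-1})=a+be$ with $a,b\in K_0$. Then $ab\neq0$, and
\[ 1=a^2+b^2+ab\,(t_1+t_1^{-1}). \]
So $t_1+t_1^{-1}\in K_0$. Therefore $K'$ is a quadratic \'etale $K_0$-algebra, whose conjugation interchanges the two coordinates.

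Let $A'$ be the integral closure of $A_0$ in $K'$. For $t\in\mathcal T$, the element $(t,t^{-1})$ lies in the finitely generated module $M\cap K'$, and its inverse lies in the conjugate module. So these elements generate only finitely many fractional ideals of $A'$. Hence they lie in finitely many cosets of the group of norm-one units of $A'$. Since $A'$ is discrete in $F\times F$, this is a discrete subgroup of $\{(t,t^{-1})\}\cong F^\times$. Such a group is virtually cyclic, and its elements of absolute value $1$ have finite order.

\Step{4}{There are nonzero vectors $v_j\in\LL\cap W$, for $j\in\Z$, such that $\tau(\pi^{-j})v_j$ is bounded.}
Let $B$ be a compact, open subgroup of $W$ whose volume exceeds the covolume of $\Lambda_W$. Each $\tau(\pi^j)B$ contains a nonzero point $(x_j,y_j)$ of $\Lambda_W$. Lift it to $(x_j,y_j,z_j)\in\LL$, with $z_j$ bounded. By Step~2, the $z_j$ take a finite number $N$ of values, and $|x_jy_j|$ is bounded away from $0$. So $|x_j|/|\pi|^j$ is bounded above and away from $0$. Hence there is some $m$, such that $x_i\ne x_j$ whenever $|i-j|\ge m$. Two of the lifts with indices $j,j+m,\dots,j+Nm$ have the same last coordinate. Let $v_j$ be their difference.

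\Step{5}{For every $J\geq1$, there exist a nonzero $v\in W$ and $\varepsilon\in F$, with $0<|\varepsilon|<1$, such that the elements $Y_j=\exp(\tau(\varepsilon^j)v)$ satisfy}
\[ Y_j\in\Lambda\quad\text{and}\quad\nu(Y_i)\,\nu(Y_j)^{-1}\in\Lambda^-,\qquad\text{for }|i|,|j|\le J. \]
The vectors $v_j$ lie in a single $B_r$. By Step~2, we may write $v_j=\tau(t_j)v^{(i)}$, where $v^{(i)}$ is one of finitely many nonzero elements of $\Lambda_W$ and $i$ depends on $j$. Then $|t_j|/|\pi|^j$ is bounded above and away from $0$.

Let $\varepsilon_i$ be given by Step~3 for $v^{(i)}$. After passing to powers, we may assume $|\varepsilon_i|=|\pi|^b$, where $b\ge1$ does not depend on $i$. Then, for each $m\in\Z$, we have
\[ v_{bm}=\tau(\rho\,\varepsilon_i^m)\,v^{(i)}, \]
where the pair $(i,\rho)$ takes only finitely many values. Color $m$ by this pair and by the coset $\Lambda^-\nu(\exp v_{bm})$. By Step~1, there are finitely many colors. Van der Waerden's theorem gives a monochromatic progression $\{m_0+jd\mid|j|\le J\}$, with $d\ge1$. Take $v=v_{bm_0}$ and $\varepsilon=\varepsilon_i^d$.

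\Step{6}{An identity in a unitary group.}
Let $R=\F_p[\zeta,\zeta^{-1}]$, where $\zeta$ is an indeterminate, with the involution $\bar\zeta=\zeta^{-1}$. Let $G_0$ be the special unitary group over $\F_p(\zeta+\zeta^{-1})$ of the antidiagonal hermitian form with entries $1,-1,1$. Its group of points over $\F_p[\zeta+\zeta^{-1}]$ is $\mathrm{SU}_3(R)$. The place at infinity splits in $\F_p(\zeta)$, so $G_0$ has rank two there. Put
\[ a_j=\exp\bigl(\zeta^jE_{12}+\zeta^{-j}E_{23}\bigr),\qquad b_j=\exp\bigl(2\zeta^{-j}E_{21}+2\zeta^{j}E_{32}\bigr). \]
Let $\Delta\subset\mathrm{SU}_3(R)$ be generated by all $a_j$ and all $b_ib_j^{-1}$.

The logarithms of the upper unitriangular elements of $\mathrm{SU}_3(R)$ are the triples $(f,\bar f,g)$, with $f,g\in R$ and $\bar g=-g$. The lower ones have the same description. In both cases, those that come from $\Delta$ form a $\tau(\zeta)$-invariant Lie ring, in which $f$ takes every value in $(\zeta-1)R$. Put $k=(\zeta-1)^2$. Applying $\tau(\zeta)-1$ shows that this Lie ring contains $(f,\bar f,0)$ for all $f\in kR$. Taking brackets shows that it contains $(0,0,k\bar kg)$ whenever $\bar g=-g$. So $\Delta$ contains congruence subgroups of both unitriangular groups.

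By Theorem~\ref{RV}, $\Delta$ has finite index in $\mathrm{SU}_3(R)$. Hence there are integers $l,J\ge1$, such that $\diag(\zeta,\zeta^{-2},\zeta)^l$ is a word in the elements $a_j$ and $b_ib_j^{-1}$ with $|i|,|j|\le J$.

\Step{7}{The contradiction.}
Apply Step~5 with this $J$. By Step~2(b), we may conjugate $\Gamma$ by a diagonal matrix so that $v=(1,1)$. The homomorphism $R\to F$ with $\zeta\mapsto\varepsilon$ sends $a_j$ to $Y_j$. By \eqref{nu}, it sends $b_j$ to $\nu(Y_j)$. So the identity of Step~6 shows that $\diag(\varepsilon,\varepsilon^{-2},\varepsilon)^l\in H$. This element has infinite order in $\PGL_3(D)$, because $|\varepsilon|\ne1$. But $H$ was assumed to be finite.
\end{proof}

\begin{thebibliography}{RRS}

\bibitem[ABS]{ABS} H.~Azad, M.~Barry, and G.~Seitz, \emph{On the structure of parabolic subgroups}, Comm. Algebra 18 (1990), 551--562.

\bibitem[BM]{BM} Y.~Benoist and S.~Miquel, \emph{Arithmeticity of discrete subgroups containing horospherical lattices}, Duke Math. J. 169 (2020), 1485--1539; arXiv:1805.00045.

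\bibitem[BO]{BO} Y.~Benoist and H.~Oh, \emph{Discrete subgroups of $\SL_3(\mathbb R)$ generated by triangular matrices}, Int. Math. Res. Not. (2010), 619--632.

\bibitem[BT1]{BT1} A.~Borel and J.~Tits, \emph{Groupes r\'eductifs}, Publ. Math. IH\'ES 27 (1965), 55--150.

\bibitem[BT2]{BT2} A.~Borel and J.~Tits, \emph{Homomorphismes ``abstraits'' de groupes alg\'ebriques simples}, Ann. of Math. 97 (1973), 499--571.

\bibitem[BrT]{BrT} F.~Bruhat and J.~Tits, \emph{Groupes alg\'ebriques sur un corps local, III}, J. Fac. Sci. Univ. Tokyo 34 (1987), 671--698.

\bibitem[CZ]{CZ} A.~Couvreur and G.~Z\'emor, \emph{Freiman's $3k-4$ theorem for function fields}, arXiv:2408.00183.

\bibitem[LW]{LW} L.~Lifschitz and D.~Witte, \emph{On automorphisms of arithmetic subgroups of unipotent groups in positive characteristic}, arXiv:math/0007127.

\bibitem[Ma]{Ma} G.~A.~Margulis, \emph{Discrete Subgroups of Semisimple Lie Groups}, Springer, 1991.

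\bibitem[O1]{Oh} H.~Oh, \emph{Discrete subgroups generated by lattices in opposite horospherical subgroups}, J. Algebra 203 (1998), 621--676.

\bibitem[O2]{Oh2} H.~Oh, \emph{$S$-arithmeticity of discrete subgroups containing lattices in horospherical subgroups}, Duke Math. J. 101 (2000), no.~2.

\bibitem[Pi]{Pi} R.~Pink, \emph{Compact subgroups of linear algebraic groups}, J. Algebra 206 (1998), 438--504.

\bibitem[Ra]{Ra} M.~S.~Raghunathan, \emph{A note on generators for arithmetic subgroups of algebraic groups}, Pacific J. Math. 152 (1992), 365--373.

\bibitem[RRS]{RRS} R.~Richardson, G.~R\"ohrle, and R.~Steinberg, \emph{Parabolic subgroups with abelian unipotent radical}, Invent. Math. 110 (1992), 649--671.

\bibitem[Ro]{Ro} L.~H.~Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.

\bibitem[Ti]{Ti} J.~Tits, \emph{Classification of algebraic semisimple groups}, Proc. Sympos. Pure Math. 9, Amer. Math. Soc., 1966, 33--62.

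\bibitem[V1]{V1} T.~N.~Venkataramana, \emph{On superrigidity and arithmeticity of lattices in semisimple groups over local fields of arbitrary characteristic}, Invent. Math. 92 (1988), 255--306.

\bibitem[V2]{V2} T.~N.~Venkataramana, \emph{On systems of generators of arithmetic subgroups of higher rank groups}, Pacific J. Math. 166 (1994), 193--212.

\bibitem[Vi]{Vi} E.~B.~Vinberg, \emph{Rings of definition of dense subgroups of semisimple linear groups}, Math. USSR Izv. 5 (1971), 45--55.

\end{thebibliography}

\end{document}
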